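# A $(1+\epsilon)$-Approximation for High-Dimensional Minimum-Cost Perfect Matching in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Splitting $n$ points into pairs of minimum total length is a basic task in statistics and combinatorial optimization. In high-dimensional Euclidean space, the bipartite version (Earth Mover's Distance) has subquadratic approximation schemes. For the general, non-bipartite problem, the best ratio known in truly subquadratic time has been $2+\epsilon$ (Goel, Indyk and Varadarajan, 2001).

We show that every ratio above 1 can be reached in truly subquadratic time. For fixed $c>1$ and $\delta>0$, we compute a $c$-approximate perfect matching of $n$ points of $\mathbb R^d$ in time $\tilde O(nd+n^{1+1/c^2+\delta}+n^{3/2+\delta})$. The algorithm builds on the way Bathie and Lagarde (2025) charge wasted work to hash collisions. We apply this accounting to the odd-set duals of the matching problem.

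A variant gives a $(1+\epsilon)$-approximation in time $\tilde O(nd)+n^{2-\Omega(\epsilon^{1/3}/\log(1/\epsilon))}$. The same time suffices for a $(3/2+\epsilon)$-approximate travelling salesman tour.

## 1 Introduction

Many procedures in data analysis begin by grouping observations into similar pairs. Subjects of an experiment are paired before a treatment is assigned [GLSR04], and two samples can be compared by pairing their union and counting the mixed pairs [Ros05]. Pairing is also the expensive step of Christofides' algorithm for the travelling salesman problem [Chr76]. In these applications any point may be paired with any other, and the points often have many coordinates.

The underlying problem is *minimum-cost perfect matching*. Given a set $X\subset\mathbb R^d$ of even size $n$, we seek a partition $M$ of $X$ into pairs that minimizes $\sum_{uv\in M}\|u-v\|_2$. A *$c$-approximation* is a perfect matching whose cost is at most $c$ times the minimum.

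The scaling algorithm of Gabow and Tarjan [GT91] takes time $\tilde O(n^{5/2})$ on the complete graph. In fixed dimension, much faster approximation schemes exist [Vai89, Aro98, VA99], but their cost grows at least exponentially with $d$. In high dimension, Goel, Indyk and Varadarajan [GIV01] used nearest neighbor search to get a $(2+\epsilon)$-approximation in subquadratic time. The factor 2 is that of the primal–dual method of Goemans and Williamson [GW95], and better distance estimates do not remove it.

For the *bipartite* problem, subquadratic $(1+\epsilon)$-approximations were found by Andoni and Zhang [AZ23] and then improved [BCJW25, JPSWZ26]. These algorithms treat matching as a flow problem. That description fails in the non-bipartite case, where the linear program has a constraint for every odd subset of $X$.

### 1.1 Our contribution

We ask whether **non-bipartite matching in high dimension can be approximated arbitrarily well in truly subquadratic time**. We prove that it can.

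**Theorem 1.** *Fix $c>1$ and $\delta>0$. There is a randomized algorithm that, with high probability, computes a $c$-approximate minimum-cost perfect matching of $n$ points of $\mathbb R^d$ in time*
$$\tilde O\big(nd+n^{1+1/c^2+\delta}+n^{3/2+\delta}\big).$$

To our knowledge, the literature contains no truly subquadratic algorithm for any fixed $c<2$. Theorem 1 gives ratio $\sqrt2$ with an exponent arbitrarily close to $3/2$, and ratio $1+\epsilon$ with exponent $2-2\epsilon+3\epsilon^2$.

The algorithm grows a sparse graph by repeatedly adding pairs that violate dual solutions. It has two components.

- **A sampler for violated pairs.** To build approximate Kruskal trees, Bathie and Lagarde [BL25] search the buckets of a locality-sensitive hash function directly, instead of turning them into a spanner. Each distance they compute either advances the search or exposes a collision between distant points, and such collisions are few in total. We use this idea to sample pairs that are close in $\mathbb R^d$ but far apart in several dendrograms at once.
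- **A solver for sparse graphs whose dual solution is a dendrogram.** We convert the duals of [GT91] into a tree with nonnegative edge lengths. The triangle inequality in this tree limits the violation on pairs that the solver has never seen.

### 1.2 Further results

For small $\epsilon$, it is better to replace hashing by the closest pair algorithm of Alman, Chan and Williams [ACW16], with a similar charging argument.

**Theorem 2.** *For fixed $\epsilon\in(0,1/2)$, a $(1+\epsilon)$-approximate minimum-cost perfect matching can be computed with high probability in time $\tilde O(nd)+n^{2-\Omega(\epsilon^{1/3}/\log(1/\epsilon))}$.*

No algorithm that writes down a $(1+\epsilon)$-spanner can match this bound for small $\epsilon$. Such spanners may need $n^{2-O(\epsilon)}$ edges, even with directed edges and Steiner vertices [JPSWZ26].

**Corollary 3.** *A $(3c/2)$-approximate travelling salesman tour of $n$ points of $\mathbb R^d$ can be computed within the time bound of Theorem 1. A $(3/2+\epsilon)$-approximate tour can be computed within the time bound of Theorem 2.*

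For comparison, doubling an approximate spanning tree gives ratio $2+\epsilon$. We do not claim that our exponents are optimal. In particular, the term $n^{3/2+\delta}$ dominates when $c>\sqrt2$. The results are theoretical, and we report no experiments.

### 1.3 Related work

The closest work is that of Beretta, Cohen-Addad, Jayaram and Waingarten [BCJW25], who reach the exponent of Theorem 2 for Earth Mover's Distance. They also sample dual constraints without listing them, split the pairs into rectangles, and use a coarse approximation of the metric to bound violations. Their duals consist of one number per point, whereas ours must handle odd sets.

Solving a linear program through samples of violated constraints goes back to Clarkson [Cla95]. Ahn and Guha [AG15] and Assadi [Ass24] use such sampling for *maximum* matching in explicitly given graphs, and our outer loop is in the same spirit. Practical matching codes also solve a sparse instance and then add violated edges [CR99].

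Duan and Pettie [DP14] approximate maximum-weight matching in linear time, but complementing the weights does not preserve relative error. The recent almost-linear algorithm of [Ope26] concerns unweighted matching. Chekuri and Quanrud [CQ18] compute $(3/2+\epsilon)$-approximate tours in $m$-edge graphs in time $\tilde O(m+n^{3/2})$, which is quadratic in our setting.

Packings of odd cuts are the classical duals of $T$-joins [EJ73], and appear as "moats" in geometric matching [JP95]. Linear-size reductions from $T$-joins to matching are known [BKVZ99]. The one in Section 5 is designed to carry approximate duals back as well.

### 1.4 Organization of the Paper

Section 2 fixes notation and normalizes the input. Section 3 gives the high level algorithm and derives Theorem 1 from its two components, which are built in Sections 4 and 5. Section 6 proves Theorem 2 and Corollary 3.

## 2 Preliminaries

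The constants $c,\delta,\epsilon$, and the parameters chosen from them, are fixed, and $n$ is large. The notation $\tilde O(\cdot)$ hides a power of $\log n$ that may depend on these constants. Arithmetic and rounding on input coordinates take unit time.

It suffices to meet both the time bound and the approximation ratio with constant probability. We can then make $O(\log n)$ independent runs, stop those that take too long, and keep the cheapest matching.

**Odd packings.** A set *separates* $u$ and $v$ if it contains exactly one of them. In that case the edge $uv$ *crosses* the set. A family of sets is *laminar* if any two members are disjoint or nested. A laminar family of nonempty subsets of an $n$-element set has fewer than $2n$ members.

An *odd packing* $y$ is a laminar family of subsets of $X$ of odd size, with weights $y_S\ge0$. We write
$$\operatorname{val}(y)=\sum_S y_S,\qquad \Delta_y(u,v)=\sum_{S\text{ separating }u,v}y_S .$$
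We store $y$ as a dendrogram with leaf set $X$, in which the edge above $S$ has length $y_S$ and any other edge has length 0. Then $\Delta_y$ is the distance in this tree. A perfect matching $M$ crosses every odd set, so
$$\operatorname{val}(y)\le\sum_{uv\in M}\Delta_y(u,v).\tag{1}$$

**Normalizing the input.** We regard points as labelled, so two of them may have the same coordinates. Define a metric by $w(u,u)=0$ and $w(u,v)=\max(\|u-v\|_2,1)$ for $u\ne v$. Let $\mathrm{opt}$ be the minimum $w$-cost of a perfect matching.

An instance is *normalized* if $d=O(\log n)$, all coordinates are integers in $[0,n^8]$, and $\mathrm{opt}\ge n^2/2$. In that case $w\le W:=n^9$.

**Lemma 4.** *Fix $\theta>0$. In time $\tilde O(nd)$ we can transform the input so that, with probability $1-o(1)$, the new instance is normalized and, for any constant $c$, every $c$-approximation for $w$ is a $(1+\theta)c$-approximation for the input.*

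*Proof.* A random projection reduces the dimension to $O(\log n)$ with distortion $1+\theta/2$ [JL84]. Let $\Lambda^*$ be the optimal Euclidean cost after projection.

Draw a standard Gaussian vector $g$. With probability $1-O(1/n)$, all pairs satisfy
$$n^{-3}\|u-v\|_2\le|\langle g,u-v\rangle|\le n\|u-v\|_2 .$$
Sort the points by $\langle g,\cdot\rangle$ and pair consecutive points. This matching is optimal on the line, so its Euclidean cost $\Lambda$ lies in $[\Lambda^*,n^4\Lambda^*]$. Rescale so that $\Lambda=n^6$. Now $n^2\le\Lambda^*\le n^6$.

Round the coordinates to integers and pass to $w$. This changes the cost of every matching by $O(n\sqrt d)=o(\Lambda^*)$.

Finally, in each coordinate, shorten to $n^7$ every larger gap between consecutive values, and translate the smallest value to 0. A pair whose distance changes has distance at least $n^7$ both before and after this step. Hence the step affects neither the optimum nor any constant-factor approximation. ∎

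From now on the instance is normalized. For a graph $H$ on $X$, let $\operatorname{dist}_H$ be its shortest path metric under the weights $w$. We need only the following standard, very coarse spanner.

**Lemma 5.** *In time $\tilde O(n)$ we can build a graph $H_0$ on $X$ that, with probability $1-o(1)$, satisfies $\operatorname{dist}_{H_0}\le\alpha w$, where $\alpha=8d^{3/2}$.*

*Proof.* For every $R=2^j$ with $1\le R<2W$, draw $\lceil3\log_2n\rceil$ randomly shifted grids of side $2dR$. Connect the points of each nonempty cell by a star.

Given $u\ne v$, choose $R$ with $w(u,v)\le R<2w(u,v)$. Each grid at this scale separates $u$ and $v$ with probability at most $1/2$. So with probability at least $1-n^{-3}$ they share a cell, and are joined by a path of weight at most $4d^{3/2}R\le\alpha w(u,v)$. A union bound over the pairs finishes the proof. ∎

## 3 High level algorithm

A packing $y$ *violates* the pair $(u,v)$ if $\Delta_y(u,v)>w(u,v)$. By (1), a packing with no violations has value at most $\mathrm{opt}$. We do not try to find such a packing. Instead we produce a sequence of packings in which each pair is only rarely violated by much.

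**Definition 6.** A *test* is a triple $(u,v,r)$ with $w(u,v)\le r$. A packing $y$ *fails* the test if $\Delta_y(u,v)>r$. A *$\gamma$-family* is a list $F$ of at most $n^3$ tests, possibly with repetitions, that contains for all $u\ne v$ a test $(u,v,r)$ with $r\le\gamma w(u,v)$.

A packing that fails a test also violates its pair. The list $F$ is never written down.

Let $\mathcal Y$ be the set of odd packings whose weights are multiples of $1/(4n)$ in $[0,nW]$. Such a packing is described by a parent and an edge length for each of $O(n)$ tree nodes. Hence $|\mathcal Y|\le e^{O(n\log n)}$.

**The two components.** The next two statements are proved in Sections 4 and 5.

**Proposition 7 (sampler).** *Fix $\gamma>1$ and $\rho\in(1/\gamma^2,1)$. In time $\tilde O(n^{1+\rho})$ we can build, with probability $1-o(1)$, a representation of a $\gamma$-family $F$ that supports the following query. Given $O(1)$ odd packings and an integer $s$, return $s$ independent uniform samples from the tests of $F$ failed by all these packings, or report that there are none. A query takes expected time $\tilde O(n^{1+\rho}+s)$.*

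**Proposition 8 (solver).** *Given a connected graph $H$ on $X$ with $m$ edges, a procedure $\mathrm{Solve}(H)$ computes in time $\tilde O(m^{3/2})$ a perfect matching $M$ of $X$ and a packing $y\in\mathcal Y$ such that*
$$\Delta_y\le\operatorname{dist}_H\qquad\text{and}\qquad w(M)\le\operatorname{val}(y)+n.$$
*The pairs of $M$ need not be edges of $H$.*

**The outer loop.** For a constant $\sigma>0$, set
$$K=n^\sigma,\qquad k=\lfloor3/\sigma\rfloor+1,\qquad s=\lceil Kn\log^2n\rceil,\qquad L=\lceil k\alpha\log n\rceil .$$
For a set $I$ of rounds, let $F_I$ be the list of tests failed by every $y_i$ with $i\in I$. In particular, $F_\emptyset=F$.

> **Algorithm 1: approximate matching from a $\gamma$-family $F$**
>
> 1. Let $H$ be the graph $H_0$ of Lemma 5.
> 2. For $t=1,\dots,L$:
>    - For each $I\subseteq\{1,\dots,t-1\}$ with $|I|<k$ and $F_I\neq\emptyset$, draw $s$ independent uniform tests from $F_I$. Add their pairs to $H$, ignoring loops and duplicates.
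>    - Set $(M_t,y_t)\gets\mathrm{Solve}(H)$.
> 3. Return the cheapest of $M_1,\dots,M_L$.

**Theorem 9.** *With probability $1-o(1)$, Algorithm 1 returns a $(\gamma+o(1))$-approximation. It makes $\tilde O(1)$ sampling queries and spends time $\tilde O(n^{3(1+\sigma)/2})$ outside them.*

The proof uses a sampling lemma in the style of Clarkson [Cla95].

**Lemma 10.** *Draw $s$ independent uniform entries from a nonempty list $P$ of pairs. With probability at least $1-e^{-n}$, every $y\in\mathcal Y$ that violates no sampled pair violates at most $|P|/K$ entries of $P$.*

*Proof.* Fix $y$ violating more than $|P|/K$ entries. The sample misses all of them with probability at most $e^{-s/K}\le e^{-n\log^2n}$. Take a union bound over $\mathcal Y$. ∎

*Proof of Theorem 9.* Since $k$ is constant and $L$ is polylogarithmic, there are $\tilde O(1)$ queries. So $H$ always has $\tilde O(n^{1+\sigma})$ edges, and Proposition 8 gives the time bound.

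Consider the query for $I$ in round $t$. The list $F_I$ is determined before its sample is drawn, so Lemma 10 applies to the pairs of its tests. The packing $y_t$ violates no sampled pair, because $\Delta_{y_t}\le\operatorname{dist}_H$. Therefore, with probability $1-o(1)$,
$$|F_{I\cup\{t\}}|\le|F_I|/K$$
for all $t$ and all $I\subseteq\{1,\dots,t-1\}$ with $|I|<k$.

Apply this inequality to the rounds of a $k$-element set $I$ in increasing order. It gives $|F_I|\le n^3/K^k<1$. Thus *no test is failed in $k$ different rounds*.

Fix $u\ne v$ and a test $(u,v,r)$ with $r\le\gamma w(u,v)$. In all but fewer than $k$ rounds, $\Delta_{y_t}(u,v)\le\gamma w(u,v)$. In the remaining rounds, $\Delta_{y_t}(u,v)\le\operatorname{dist}_{H_0}(u,v)\le\alpha w(u,v)$. Hence
$$\frac1L\sum_{t=1}^L\Delta_{y_t}(u,v)\le\Big(\gamma+\frac{k\alpha}{L}\Big)w(u,v).$$
Sum this over the pairs of an optimal matching, and use (1) and Proposition 8:
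$$\min_t w(M_t)\le n+\frac1L\sum_{t=1}^L\operatorname{val}(y_t)\le n+\Big(\gamma+\frac1{\log n}\Big)\mathrm{opt}.$$
The claim follows because $\mathrm{opt}\ge n^2/2$. ∎

*Proof of Theorem 1.* Decreasing $\delta$ if necessary, assume that $\rho:=1/c^2+\delta<1$. Choose $\gamma\in(1,c)$ with $1/\gamma^2<\rho$, and then $\theta>0$ with $(1+\theta)\gamma<c$. Normalize the input by Lemma 4. Run Algorithm 1 with $\sigma=2\delta/3$ and the family of Proposition 7.

By Theorem 9, the ratio is $(1+\theta)(\gamma+o(1))\le c$. The queries take expected time $\tilde O(n^{1+\rho}+n^{1+\sigma})$, and the calls to the solver take time $\tilde O(n^{3/2+\delta})$. ∎

## 4 Algorithm for sampling failed tests

This section proves Proposition 7. We use the locality-sensitive hash functions of Andoni and Indyk.

**Theorem 11 ([AI06]).** *Fix $\gamma_0>1$ and $\rho_0>1/\gamma_0^2$, and let $d=O(\log n)$. For every $R>0$ there is a distribution of functions $h$ on $\mathbb R^d$ such that*

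- *$\|u-v\|_2\le R$ implies $\Pr[h(u)=h(v)]\ge n^{-\rho_0}$;*
- *$\|u-v\|_2\ge\gamma_0R$ implies $\Pr[h(u)=h(v)]\le1/n$.*

*Drawing $h$ and evaluating it on $n$ points takes time $n^{1+o(1)}$.*

A *bucket* of $h$ is a maximal set of points with the same hash value. The spanner construction of [HIS13] makes every bucket free of distant pairs, which increases the exponent. Following [BL25], we allow distant pairs and count them.

**Definition 12.** A *$\gamma$-cover* is a list of pairs $(B,r)$, with $B\subseteq X$ and $r>0$, such that any two distinct points $u,v$ lie in some $B$ whose label satisfies $w(u,v)\le r\le\gamma w(u,v)$.

Each entry $(B,r)$ and each $(u,v)\in B\times B$ give a *collision* $(u,v,r)$. The collision is *near* if $w(u,v)\le r$, and *far* otherwise. Collisions are counted with multiplicity. The *size* of the cover is $\sum|B|$ plus the number of far collisions.

Near collisions do not count towards the size, and there may be quadratically many of them.

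**Overview of the algorithm.** The tests are the near collisions of a cover. A query has two steps.

- We describe all collisions, near or far, whose distance exceeds $r$ in each of the given dendrograms. This step uses no Euclidean distances.
- We compute Euclidean distances to discard the far collisions. The size of the cover pays for this work.

A *rectangle* is a nonempty product $A\times A'\subseteq X\times X$, stored by listing its two sides. Its *length* is $|A|+|A'|$ and its *area* is $|A||A'|$. We need two lemmas.

**Lemma 13.** *For $\gamma,\rho$ as in Proposition 7, we can build in time $\tilde O(n^{1+\rho})$ a list that, with probability $1-o(1)$, is a $\gamma$-cover of size at most $Q:=n^{1+\rho}$.*

**Lemma 14.** *An odd packing $y$ can be preprocessed in time $\tilde O(n)$ so that the following holds. Given a rectangle $A\times A'$ and $r>0$, we can partition*
$$\{(u,v)\in A\times A':\Delta_y(u,v)>r\}$$
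*into rectangles of total length $O((|A|+|A'|)\log^2n)$, in time $\tilde O(|A|+|A'|)$.*

### 4.1 Proof of Proposition 7

Let $F$ be the list of near collisions of the cover from Lemma 13. It has at most $\sum|B|^2\le nQ\le n^3$ entries, so it is a $\gamma$-family.

> **Algorithm 2: sampling the tests failed by $y_1,\dots,y_j$**
>
> 1. For each entry $(B,r)$ of the cover, create the rectangle $B\times B$ with label $r$.
> 2. For $i=1,\dots,j$, replace each rectangle by those that Lemma 14 gives for $y_i$ and its label. The new rectangles keep the label.
> 3. Let $Z$ be the total area of the rectangles.
> 4. If $Z\le2Q$, list all their collisions and delete the far ones. Sample from the rest, or report that none remain.
> 5. If $Z>2Q$, draw uniform collisions from the rectangles and reject the far ones, until $s$ have been accepted.

After step 2, the rectangles contain exactly the collisions $(u,v,r)$ with $\Delta_{y_i}(u,v)>r$ for all $i$, each with its original multiplicity. The near ones are the tests that we must sample. Both steps 4 and 5 therefore return independent uniform samples.

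The total length is at most $2Q$ after step 1, and each iteration of step 2 multiplies it by $O(\log^2n)$. Since $j=O(1)$, steps 1–3 take time $\tilde O(Q)$. Step 4 takes time $\tilde O(Q+s)$.

In step 5, we draw a collision by choosing a rectangle with probability proportional to its area, and then a uniform point on each side. With prefix sums of the areas, this takes time $\tilde O(1)$. The *whole cover* has at most $Q$ far collisions, so each draw is accepted with probability at least $1-Q/Z>1/2$. The draws thus take expected time $\tilde O(s)$.

This argument holds for all packings, including those that depend on the hash functions. ∎

### 4.2 Proof of Lemma 13

Choose $\gamma_0\in(1,\gamma)$ and $\rho_0$ with $1/\gamma_0^2<\rho_0<\rho$, and let $\tau=\gamma/\gamma_0$. For each $R=\tau^j$ with $1\le R<\tau W$, draw $\lceil3n^{\rho_0}\ln n\rceil$ independent functions from Theorem 11. List their buckets with the label $r=\gamma_0R$. This takes time $n^{1+\rho_0+o(1)}$.

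Given $u\ne v$, choose $R$ with $w(u,v)\le R<\tau w(u,v)$. Then $w(u,v)\le r\le\gamma w(u,v)$. The probability that $u$ and $v$ share no bucket at this scale is at most $n^{-3}$. So the list is a $\gamma$-cover with probability at least $1-1/n$.

A far collision has $w(u,v)>r>1$, and hence $\|u-v\|_2>\gamma_0R$. Each function therefore produces at most $n$ far collisions in expectation. It also contributes $n$ to $\sum|B|$. The expected size is $\tilde O(n^{1+\rho_0})=o(Q)$, and Markov's inequality completes the proof. ∎

### 4.3 Proof of Lemma 14

Insert edges of length 0 so that the dendrogram has maximum degree 3 and $O(n)$ nodes. Any tree of maximum degree 3 with at least two nodes has an edge whose removal leaves at most $3/4$ of the nodes on each side. Cut such an edge and recurse on both sides. Call the subtrees that arise *pieces*.

Each point $u$ lies in $O(\log n)$ pieces. For each of them that is cut, store the side containing $u$ and the distance $\ell(u)$ from $u$ to the midpoint of the cut edge. This takes time $\tilde O(n)$.

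Pairs with $u=v$ can be ignored, since $r>0$. For $u\ne v$, exactly one piece has $u$ and $v$ on opposite sides of its cut edge. In that piece, $\Delta_y(u,v)=\ell(u)+\ell(v)$.

Group the points of $A$ and $A'$ by piece and side. For each piece that occurs and each of its two sides, let $A_0$ be the points of $A$ on that side and $A'_0$ the points of $A'$ on the other. These sets have total size $O((|A|+|A'|)\log n)$.

Sort $A'_0$ by $\ell$. For $u\in A_0$, the points $v\in A'_0$ with $\ell(v)>r-\ell(u)$ form a suffix. Split this suffix into $O(\log n)$ dyadic intervals of the sorted order. For each dyadic interval $P$ that is used, output the rectangle $\{u:u\text{ uses }P\}\times P$.

Every required pair appears exactly once. Each point of $A_0$ or $A'_0$ appears in $O(\log n)$ of the rectangles made from these two sets. This gives the bounds on length and time. ∎

## 5 Odd Packings via Weighted Matching

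This section proves Proposition 8. The usual duals of perfect matching allow negative weights on single vertices, so they do not define a tree metric. We run the matching algorithm on a graph in which each vertex has several interchangeable copies. The symmetry then lets us discard all negative weights at negligible cost.

### 5.1 Duals of the scaling algorithm

The algorithm of Gabow and Tarjan ends with dual variables that satisfy relaxed complementary slackness. We state these conditions as in [DPS18, Property 2].

**Theorem 15 ([GT91]).** *Let $G$ be a graph with $\nu$ vertices and $O(\nu)$ edges that has a perfect matching. Let its weights $\bar w$ be even integers of absolute value $\nu^{O(1)}$. In time $\tilde O(\nu^{3/2})$ one can compute*

- *a perfect matching $M_G$,*
- *a laminar family $\Omega$ of odd sets of size at least 3, each crossed by exactly one edge of $M_G$, and*
- *numbers $p(a)$ for the vertices and $z(S)\ge0$ for $S\in\Omega$,*

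*such that $f(ab):=p(a)+p(b)+\sum_{S\ni a,b}z(S)$ satisfies $f\ge\bar w-2$ on all edges and $f\le\bar w$ on $M_G$.*

We extend the notation $\operatorname{val}$ and $\Delta$ to families with weights of either sign.

**Corollary 16.** *Let $G$ be as above, with nonnegative integer costs $\kappa\le\nu^{O(1)}$, and let $\nu^{-O(1)}\le\eta<1$. In time $\tilde O(\nu^{3/2})$ we can compute a minimum-cost perfect matching $M_G$ and weights $\pi$ on a laminar family of odd sets containing all singletons, such that:*

- *$\pi_S\ge0$ whenever $|S|>1$;*
- *$\Delta_\pi(e)\le\kappa(e)$ for every edge $e$;*
- *$\operatorname{val}(\pi)\ge\kappa(M_G)-\eta$.*

*Proof.* Apply Theorem 15 with $\bar w=-2D\kappa$, where $D=\lceil\nu/\eta\rceil$. Set
$$\pi_S=\frac{z(S)}{4D}\quad(S\in\Omega),\qquad \pi_{\{a\}}=-\frac1{2D}\Big(p(a)+1+\frac12\sum_{S\ni a}z(S)\Big).$$
Expanding gives $2D\,\Delta_\pi(e)=-f(e)-2$. So $\Delta_\pi\le\kappa$ on all edges, and $\Delta_\pi\ge\kappa-1/D$ on $M_G$.

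The matching $M_G$ crosses each set exactly once. Hence $\operatorname{val}(\pi)=\sum_{e\in M_G}\Delta_\pi(e)\ge\kappa(M_G)-\eta$.

Every perfect matching crosses each singleton exactly once and each other set at least once, so it costs at least $\operatorname{val}(\pi)$. Since costs are integers and $\eta<1$, the matching $M_G$ is optimal. ∎

### 5.2 Proof of Proposition 8

**The auxiliary graph.** Give each edge of $H$ the cost $\kappa=\lfloor w\rfloor$. Replace each point $x$ by a path of $\deg_H(x)$ nodes joined by edges of cost 0, and attach each original edge at $x$ to its own node. Call one node of this path a *terminal*, and identify it with $x$. The resulting graph $\hat H$ has $N=2m$ nodes and maximum degree at most 3.

A *join* is an edge set of $\hat H$ whose nodes of odd degree are exactly the terminals. Let $\mu$ be the minimum cost of a join. Since $n$ is even, every spanning tree contains a join. Taking a spanning tree that includes all edges of cost 0 shows that $\mu\le nW$.

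Now build a graph $G$. Replace each node $v$ by a clique $C_v$, with 7 vertices if $v$ is a terminal and 8 otherwise. The edges of these cliques are called *internal* and have cost 0. Replace each edge $uv$ of $\hat H$ by all edges between $C_u$ and $C_v$, each of cost $\kappa(uv)$. The graph $G$ has at most $8N$ vertices and $O(N)$ edges.

Given a perfect matching of $G$, the edges of $\hat H$ that it uses an odd number of times form a join of no greater cost. Conversely, a join lifts to a perfect matching of the same cost. This lift matches at most three vertices of each clique externally, so it has at least two internal edges in every clique.

Thus the minimum cost in $G$ is $\mu$. Moreover, permuting the vertices of a clique preserves costs, which gives the following property.

> $(*)$ Any internal edge, and any two disjoint internal edges, belong to some minimum-cost perfect matching of $G$.

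Apply Corollary 16 to $G$ with $\eta=1/(136N^2nW)$, and put $\beta=17N\eta$.

**The matching.** Turn $M_G$ into a join of cost $\mu$ and contract the paths of cost 0. This gives a subgraph of $H$ in which every point has odd degree. Each of its components therefore has even size. Take a spanning forest of this subgraph. Its $w$-weight is at most $\mu+n-1$.

Process each tree from the leaves upwards. At a point $x$, pair up as many as possible of $x$ and the points passed up by its children, and pass up the one that may remain. This pairs all points along edge-disjoint paths. By the triangle inequality, the resulting perfect matching $M$ satisfies
$$w(M)\le\mu+n-1.\tag{2}$$

**Removing the negative weights.** Call a set of the laminar family *pure* if it is a union of cliques. Let $\pi^\circ$ be the restriction of $\pi$ to the pure sets. Its weights are nonnegative, and we may view its sets as sets of nodes of $\hat H$.

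**Lemma 17.** *We have $\operatorname{val}(\pi^\circ)\ge\mu-\beta$. For every edge $uv$ of $\hat H$, we have $\Delta_{\pi^\circ}(u,v)\le\kappa(uv)+2\beta$.*

*Proof.* Let $M'$ be a minimum-cost perfect matching of $G$, and let $\chi(S)$ be the number of its edges that cross $S$. Then
$$\sum_{e\in M'}\big(\kappa(e)-\Delta_\pi(e)\big)+\sum_S\pi_S\big(\chi(S)-1\big)=\mu-\operatorname{val}(\pi)\le\eta.\tag{3}$$
Every term on the left is nonnegative, since $\chi(S)\ge1$ with equality for singletons.

Call a set *bad* if two disjoint internal edges cross it. By $(*)$ and (3), every internal edge $e$ has $-\eta\le\Delta_\pi(e)\le0$, and every bad set has $0\le\pi_S\le\eta$. The family has at most $16N$ sets, so the bad sets have total weight at most $16N\eta$.

A set that splits two cliques is bad. So is a set that splits a clique with at least two vertices on each side. Hence a set that is neither pure nor bad splits exactly one clique, and separates a single vertex $a$ from the rest of that clique. Call it an *$a$-set*. Let $q_a$ be the total weight of the $a$-sets, which include $\{a\}$.

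For distinct $a,b$ in the same clique, $\Delta_\pi(a,b)$ equals $q_a+q_b$ plus the weight of some bad sets. Therefore
$$-\beta\le q_a+q_b\le0 .$$
Summing over all pairs in each clique gives $\sum_aq_a\le0$. Using a third vertex $b'$ of the clique, we also get
$$2q_a=(q_a+q_b)+(q_a+q_{b'})-(q_b+q_{b'})\ge-2\beta .$$

The first claim now follows:
$$\operatorname{val}(\pi^\circ)\ge(\mu-\eta)-16N\eta-\sum_aq_a\ge\mu-\beta .$$

For the second claim, choose $a\in C_u$ and $b\in C_v$ uniformly at random. We have $\mathbb E\,\Delta_\pi(a,b)\le\kappa(uv)$, and the pure sets contribute exactly $\Delta_{\pi^\circ}(u,v)$ to this expectation.

Fix $a_0\in C_u$. An $a_0$-set does not split $C_v$. So it separates $a$ and $b$ either exactly when $a=a_0$ or exactly when $a\ne a_0$. In both cases the probability is at least $1/|C_u|$. It equals $1/|C_u|$ for $\{a_0\}$, the only $a_0$-set whose weight can be negative. The $a_0$-sets thus contribute at least $q_{a_0}/|C_u|\ge-\beta/|C_u|$.

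Summing over $a_0\in C_u$ gives a contribution of at least $-\beta$, and the same holds for $C_v$. All other singletons contribute 0, and all other sets have nonnegative weight. Hence $\kappa(uv)\ge\Delta_{\pi^\circ}(u,v)-2\beta$. ∎

**The packing.** A pure set has odd size in $G$, so it contains an odd number of terminal cliques. Replace each pure set by its set of terminals, adding up the weights of sets that become equal. This gives an odd packing $y'$ on $X$ of value at least $\mu-\beta$.

Let $\zeta=2N\beta=1/(4nW)$. Summing the bound of Lemma 17 along a shortest path of $\hat H$, we get for distinct $u,v\in X$
$$\Delta_{y'}(u,v)\le\operatorname{dist}_H(u,v)+\zeta\le(1+\zeta)\operatorname{dist}_H(u,v).$$
Obtain $y$ by dividing the weights by $1+\zeta$ and rounding them down to multiples of $1/(4n)$. Then $\Delta_y\le\operatorname{dist}_H$. Every odd subset of $X$ separates some pair, so each weight is at most $nW$ and $y\in\mathcal Y$. Finally,
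$$\operatorname{val}(y)\ge\mu-\beta-\zeta\mu-\frac{2n}{4n}\ge\mu-1 .$$
Together with (2), this gives $w(M)\le\operatorname{val}(y)+n$.

**Running time.** Corollary 16 takes time $\tilde O(m^{3/2})$. To find the pure sets, record the size of each clique at the lowest common ancestor of its vertices in the laminar tree. A set is pure exactly when the records in its subtree add up to its size. This step and all the others take time $\tilde O(m)$. ∎

## 6 Faster Matching via Closest Pairs, and Tours

### 6.1 Proof of Theorem 2

We keep Algorithm 1 and change the sampler, using the following result.

**Theorem 18 ([ACW16]).** *Fix $\epsilon'\in(0,1/2)$. Given two sets of $g$ points in dimension $O(\log g)$ with polynomially bounded integer coordinates, a $(1+\epsilon')$-approximate Euclidean closest pair between them can be found with probability at least $2/3$ in time $\tilde O(g^{2-\phi})$, where $\phi=\Omega(\epsilon'^{1/3}/\log(1/\epsilon'))$.*

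Let $\epsilon'=\epsilon/4$ and $\lambda=1+\epsilon'$. Normalize the input with a $\theta$ such that $(1+\theta)\lambda^2<1+\epsilon$. For $u\ne v$, let $R(u,v)$ be the least power of $\lambda$ that is at least $w(u,v)$. The tests $(u,v,\lambda R(u,v))$, one for each ordered pair, form a $\lambda^2$-family $F$.

Run Algorithm 1 with $\sigma=1/4$. By Theorem 9, the result is a $(1+\epsilon)$-approximation for the input, and the time outside the queries is $\tilde O(n^{15/8})$.

A sample from $F_\emptyset$ is just a uniform pair. Applied to these samples, Lemma 10 shows that with probability $1-o(1)$ each $y_t$ violates at most $n^2/K=n^{7/4}$ ordered pairs. We use this bound to list all tests failed by $y_t$. A query with $I\ne\emptyset$ is then answered by intersecting lists, in time $\tilde O(n^{7/4})$.

Fix $t$ and one of the $O(\log n)$ possible values $R$ of $R(u,v)$. By Lemma 14, partition $\{(u,v):\Delta_{y_t}(u,v)>\lambda R\}$ into rectangles of total length $\tilde O(n)$. We must find the pairs in these rectangles with $R(u,v)=R$. All such pairs have $\|u-v\|_2\le R$.

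Let $g=\lceil n^{1/10}\rceil$. Cut each side of each rectangle into groups of $g$ points, leaving fewer than $g$ over. Inspect directly all pairs that involve a leftover point, in time $\tilde O(ng)$. The other pairs form at most $n^2/g^2$ disjoint blocks of dimensions $g\times g$.

Run Theorem 18 on each block $O(\log n)$ times, so that the error probability per block is at most $n^{-3}$. If a pair at distance at most $\lambda R$ is found, inspect the entire block. Unless an error occurs, every block containing a required pair is inspected.

The pair that triggers an inspection satisfies $w(u,v)\le\lambda R<\Delta_{y_t}(u,v)$, so it is violated. We charge the inspection to this pair. The blocks are disjoint, so at most $n^{7/4}$ of them are inspected. The time for this $t$ and $R$ is
$$\tilde O\Big(ng+\frac{n^2}{g^2}\,g^{2-\phi}+n^{7/4}g^2\Big)=\tilde O\big(n^{2-\phi/10}+n^{39/20}\big).$$
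There are $\tilde O(1)$ choices of $t$ and $R$, and the theorem follows. ∎

### 6.2 Proof of Corollary 3

A $c$-approximate Euclidean minimum spanning tree can be computed in time $\tilde O(nd+n^{1+1/c^2+\delta})$ by [HIM12, AI06] (see also [BL25]). For $c=1+\epsilon$, it can be computed within the bound of Theorem 2 [ACW16].

We follow Christofides [Chr76]. Let $\Gamma$ be the length of an optimal tour. The approximate tree has length at most $c\Gamma$. Shortcut the optimal tour to the points of odd degree in this tree, and take alternate edges. This shows that these points have a perfect matching of cost at most $\Gamma/2$. Theorem 1 or 2 therefore finds one of cost at most $c\Gamma/2$.

The tree and the matching form a connected multigraph with even degrees. Shortcutting an Euler tour of it gives a tour of length at most $3c\Gamma/2$. For the second statement, take $c=1+2\epsilon/3$. ∎
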